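\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title{K\"ahler-Einstein metrics, iterated Wronskians and arithmetic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algebraic formula, involving no integrals, for the K\"ahler-Einstein metric of a projective manifold whose canonical line bundle is ample, trivial or anti-ample (in the last case assuming that the metric exists). Starting from a projective embedding, an explicit recursion made of products and Wronskians yields embeddings whose Fubini-Study potentials converge uniformly to the K\"ahler-Einstein potential. The recursion makes sense at every place of a number field. When the canonical line bundle is ample it converges, at a prime of semistable reduction, to the metric defined by the integral pluricanonical forms. Thus the analogy proposed by Manin between K\"ahler-Einstein metrics and minimal models is realized by a single formula. We also prove a universal Monge-Amp\`ere inequality for Wronskians and deduce that the K\"ahler-Ricci flow preserves arithmetic positivity, up to an explicit constant. The same inequality gives an explicit lower bound for Faltings heights of Calabi-Yau manifolds, an absolute lower bound for K3 surfaces, and algebraic points of bounded height on all arithmetic Fano manifolds.
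\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A K\"ahler-Einstein metric on a projective manifold $X$ is determined by algebraic data, but it is obtained by solving a nonlinear partial differential equation. The paper \cite{Be1} of Berman is motivated by two questions about this situation. Can the metric be written down directly in terms of the algebraic geometry of $X$? When $X$ is defined over a number field, does the metric play the part of a minimal model at the infinite places, as suggested by Manin \cite{Ma}?

The answer to the first question given in \cite{Be1} expresses the metric as a limit of integrals of Vandermonde type determinants over $X(\C)^N$. The constructions of Donaldson \cite{Do} and Tsuji \cite{Ts} are also based on integration. This makes them difficult to apply to the second question, since integration over $X(\C)$ does not respect integral structures.

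In the present paper we construct K\"ahler-Einstein metrics by \emph{differentiation}. The construction is defined over $\Z$, and we use it to address both questions.

\subsection{K\"ahler-Einstein geometry and iterated Wronskians}

Let $X$ be a projective manifold of dimension $n\ge1$. We use additive notation for line bundles and their metrics, so that a metric is given by a \emph{weight} $\phi$ and the squared norm of a section $s$ is $|s|^2e^{-\phi}$. By a \emph{system} $S$ we mean a finite ordered family of sections of one line bundle. Its Fubini-Study weight is
\[
\phi_S:=\log\sum_{s\in S}|s|^2 .
\]
We write $SS'$ for the family of all products $ss'$, repetitions included, so that $\phi_{SS'}=\phi_S+\phi_{S'}$.

Set $D_j:=\binom{n+j}{n}$. The \emph{Wronskian} of $D_j$ sections of a line bundle $M$ is defined, in local coordinates and a local frame, by
\[
W_j(s_1,\dots,s_{D_j}):=\det\Big(\frac{\partial^\alpha s_i}{\alpha!}\Big)_{i\le D_j,\ |\alpha|\le j}.
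\]
It is a global section of the determinant of the bundle of $j$-jets of $M$, which is $D_j(M+\frac{j}{n+1}K_X)$. We denote by $W_j(S)$ the system of Wronskians of all subfamilies of $S$ with $D_j$ members.

Now assume that
\[
K_X=\beta L,\qquad \beta\in\{1,0,-1\},
\]
with $L$ ample. Fix a basis $S_0$ of $H^0(X,k_0L)$, where $k_0$ is so large that $S_0$ generates the section ring of $k_0L$. Let $q$ be a large integer. A system of sections of $kL$ is said to have \emph{level} $k$. For such a system $S$ we set
\begin{equation}\label{eq:T}
R:=S^{\,q^3-qk_0}\,S_0^{\,qk},\qquad J:=kq^2,\qquad
T_q(S):=\prod_{j=0}^{J}W_j(R)^{p/D_j},
\end{equation}
where $p:=k_0\,(D_J)!$ only serves to clear denominators. This is again a system of sections of a multiple of $L$. Finally, let
\[
S^{(q)}:=T_q\circ\dots\circ T_q\,(S_0)\qquad(\lfloor q\log q\rfloor\text{ times})
\]
and denote its level by $k(q)$. The system $S^{(q)}$ is obtained from $S_0$ by finitely many products, derivatives and determinants. In particular, it is defined over the same field as the initial data.

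\subsubsection{The archimedean places}

\begin{thm}\label{thm:A}
Let $X$ be a complex projective manifold with $K_X=\beta L$ as above. If $\beta=-1$, assume that $X$ admits a K\"ahler-Einstein metric. Then there are a weight $\phi_{KE}$ on $L$ whose curvature form is K\"ahler-Einstein, real numbers $c_q$ and constants $C,\gamma>0$ such that, for all large $q$,
\[
\sup_X\Big|\frac1{k(q)}\log\sum_{s\in S^{(q)}}|s|^2-c_q-\phi_{KE}\Big|\le Cq^{-\gamma}.
\]
\end{thm}

To our knowledge this is the first general formula for K\"ahler-Einstein metrics which involves neither integration nor the solution of an auxiliary equation. In the Fano case no hypothesis beyond the existence of the metric is needed. The iteration is essential: on a curve the Weierstrass points of $kK_X$ equidistribute with respect to the Bergman measure, and not the hyperbolic one \cite{Ne}.

\subsubsection{The finite places}

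Let now $X$ and $S_0$ be defined over a number field $F$, with $\beta=1$. Let $v$ be a finite place, $\cO_v\subset F$ its valuation ring and $\pi$ a uniformizer. By a \emph{$v$-adic point} we mean a point of $X$ with values in a real-valued field extension of $(F,|\cdot|_v)$. A proper model $\cX$ of $X$ over $\cO_v$ is called \emph{semistable} if it is Zariski locally \'etale over $\cO_v[y_0,\dots,y_n]/(y_0\cdots y_r-\pi)$, for some $r$. Write $\cK$ for its relative canonical line bundle and set
\[
\phi_{\cX}:=\sup\Big\{\frac1m\log|\sigma|_v^2\ :\ m\ge1,\ \sigma\in H^0(\cX,m\cK)\Big\}.
\]
If the ring $\bigoplus H^0(\cX,m\cK)$ is finitely generated, this is the metric defined by the canonical model of $X$ over $\cO_v$.

\begin{thm}\label{thm:B}
Assume that $K_X$ is ample and that $X$ has a semistable model $\cX$ at $v$. Then, at all $v$-adic points,
\[
\frac1{k(q)}\log\max_{s\in S^{(q)}}|s|_v^2\longrightarrow\phi_{\cX}.
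\]
The convergence is uniform if the canonical ring of $\cX$ is finitely generated.
\end{thm}

The initial embedding may have arbitrarily bad reduction at $v$, and the model $\cX$ does not enter the definition of $S^{(q)}$. Earlier support for Manin's analogy comes from Odaka's theorem that his modular height is minimized by minimal-like models with K\"ahler-Einstein metrics \cite{Od}, and from degenerations over a complex disc \cite{PS}. Here one sequence of sections produces both objects. As a consequence, there is an analogue of Tate's limit formula for the N\'eron-Tate height.

\begin{cor}\label{cor:tate}
Assume that $K_X$ is ample and that $X$ has, at every finite place, a semistable model with finitely generated canonical ring. Let $h_{KE}$ be the height defined by the canonical model and the K\"ahler-Einstein metrics, and let $h$ be the Weil height on projective space, with the $\ell^2$-norm at infinity. Then there are real numbers $c_q'$ such that
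\[
\frac{1}{k(q)}\,h\big(S^{(q)}(P)\big)-c'_q\longrightarrow h_{KE}(P)
\]
uniformly for $P\in X(\bar F)$.
\end{cor}

The hypotheses hold for every curve of genus at least two, after a finite extension of $F$.

\subsection{Arithmetic positivity}

Over a complex base the K\"ahler-Ricci flow preserves positivity in families \cite{Be2,BT}. This is proved by differentiating along the base, which cannot be done over $\Z$. Wronskians only use derivatives along the fibers, and they allow us to prove an arithmetic counterpart (Theorem \ref{thm:flow}). We state here what the method gives when $-K_X$ is semi-ample.

By a \emph{smooth model} of a smooth, projective, geometrically connected variety $X$ over $F$ we mean a smooth, separated, surjective $\cO_F$-scheme $\cU$ of finite type with generic fiber $X$. It need not be proper. N\'eron models are examples, as are the smooth loci of projective models with reduced fibers. We write $\epsilon(L)$ for the infimum of the Seshadri constants of $L$ at the geometric points of $X$, $\avg_\sigma$ for the average over the embeddings $\sigma:F\to\C$, and $d\lambda$ for Lebesgue measure in local coordinates.

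\begin{thm}\label{thm:C}
Let $\cU$ be a smooth model of $X$ and let $s_1,\dots,s_r\in H^0(\cU,-k\cK)$ have no common zero on $X$. Then, for every ample line bundle $L$ on $X$,
\[
\avg_\sigma\ \log\int_{X_\sigma}\Big(\sum_i|s_i|^2\Big)^{-1/k}d\lambda\ \le\ \log\Big(188^n\frac{L^n}{\epsilon(L)^n}\Big).
\]
\end{thm}

The right hand side is independent of the number field, the model and the sections.

\subsubsection{Calabi-Yau manifolds}

When $K_X$ is trivial, define the Faltings height by
\[
h_{\rm Fal}(X):=\inf\frac{\widehat{\deg}\,H^0(\cU,\cK)}{[F':\Q]},\qquad
\|\Omega\|_\sigma^2:=\int_{X_\sigma}|\Omega|^2d\lambda,
\]
where the infimum runs over all finite extensions $F'$ and all smooth models of $X_{F'}$. For an abelian variety this is the stable Faltings height, by the N\'eron mapping property.

\begin{cor}\label{cor:CY}
If $K_X$ is trivial and $L$ is ample, then
\[
h_{\rm Fal}(X)\ge-\frac12\log\Big(188^n\frac{L^n}{\epsilon(L)^n}\Big)
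\ge-\frac12\log L^n-\frac n2\log\big(94(n^2+n+2)\big).
\]
Moreover, the Faltings heights of all K3 surfaces over $\bar\Q$ are bounded from below by an absolute constant.
\end{cor}

For abelian varieties a sharper bound, linear in the dimension, is due to Bost \cite{Bo}. His proof uses theta functions, which have no counterpart on a general Calabi-Yau manifold.

\subsubsection{Fano manifolds}

\begin{cor}\label{cor:Fano}
Let $\cX$ be a normal projective flat $\cO_F$-scheme with generic fiber $X$ as above, such that $-\cK$ is a relatively ample $\Q$-line bundle. Let $\phi$ be a continuous, conjugation invariant, plurisubharmonic weight on $-K_X$ with $\int_{X_\sigma}e^{-\phi}d\lambda=1$ for all $\sigma$. Then
\[
\inf_{P\in X(\bar F)}h_\phi(P)\le\frac12\log\Big(188^n\frac{(-K_X)^n}{\epsilon(-K_X)^n}\Big)\le C_n,
\]
where $C_n$ only depends on $n$.
\end{cor}

In \cite{Be3} an estimate of this kind is derived, for K-semistable $X$, from the height conjecture of Andreasson and Berman \cite{AB}. The corollary requires neither the conjecture nor any stability. It is an arithmetic analogue of the theorem of Koll\'ar, Miyaoka and Mori that the relative anticanonical bundle of a smooth family over a projective curve is never ample \cite{KMM}.

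We should point out the limits of these results. We do not prove the conjecture in \cite{AB}, which is a sharp bound on the height of $\cX$ itself. The variety $X$ is always smooth. The levels $k(q)$ grow very fast, so Theorem \ref{thm:A} is not meant as a numerical method.

\subsubsection*{Organization}

Section \ref{sec:outline} explains the ideas and where they come from. Section \ref{sec:setup} contains the Monge-Amp\`ere inequality for Wronskians. Theorem \ref{thm:A} is proved in Section \ref{sec:arch} and Theorem \ref{thm:B} in Section \ref{sec:finite}. The arithmetic inequalities are proved in Section \ref{sec:arith}, which only depends on Section \ref{sec:setup}.

\section{Outline of the proofs and relations to Pl\"ucker formulas}\label{sec:outline}

For a smooth weight $\phi$ write $\MA(\phi):=\det(\partial^2\phi/\partial z_a\partial\bar z_b)$. First order Wronskians satisfy the classical identity
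\[
\phi_{W_1(S)}=(n+1)\phi_S+\log\MA(\phi_S).
\]
Thus passing from $S$ to $W_1(S)$ is one explicit Euler step for the K\"ahler-Ricci flow. Iterating it does not lead to the K\"ahler-Einstein metric. The time step is inversely proportional to the level, so the steps are summable, and each step loses two derivatives.

Both difficulties disappear if the order of the jets is proportional to the level. The time step $\tau$ is then fixed. Moreover, to leading exponential order the Wronskians are controlled by the \emph{values} of $\phi_S$. From above this follows from Cauchy's inequalities. From below it follows from a division theorem, which is the reason for the factor $S_0^{qk}$ in \eqref{eq:T}. We obtain a stable and consistent approximation scheme for the flow, in the spirit of Barles and Souganidis \cite{BS}.

At a finite place the division theorem of Skoda is replaced by the uniform Brian\c con-Skoda theorem of Huneke. The role of $\MA(\phi)$ is played by the norms of logarithmic forms $d\log x_1\wedge\dots\wedge d\log x_n$, as in Temkin's metrization of the canonical bundle \cite{Te}.

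The constants in these arguments depend on $X$. For the arithmetic applications we need a universal estimate. For a holomorphic curve the infinitesimal Pl\"ucker formulas \cite[Ch.~2.4]{GH} say that the weights $\phi_{W_j(S)}$ solve the Toda system \cite{Dol}. In higher dimensions we prove an inequality of the same shape. It shows that the product in \eqref{eq:T} is a subsolution of the \emph{implicit} Euler scheme, that is, of the Ricci iteration \cite{Ru}. Since Wronskians of integral sections are integral, the maximum principle can then be played against the product formula. Wronskians were used to prove positivity for families of curves by Arakelov \cite{Ar}. Jets of high order are basic to Bost's slope method \cite{Bo}, and they are combined with Seshadri constants on abelian varieties in \cite{Ga}.

\section{Analytic setup}\label{sec:setup}

\subsection{Setup}

We trivialize $K_X$ by $dz_1\wedge\dots\wedge dz_n$. If $\phi$ is strictly plurisubharmonic (psh) on $L$, then $\log\MA(\phi)$ is a weight on $K_X$ and
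\begin{equation}\label{eq:vol}
\int_X\MA(\phi)\,d\lambda=\pi^nL^n/n!.
\end{equation}
The mean value of each $\alpha_a$ over the multi-indices $|\alpha|\le j$ is $j/(n+1)$.

Let $L$ be a $\Q$-line bundle and $R$ a system of sections of the line bundle $NL$. Given $J$ we set
\begin{equation}\label{eq:Psi}
w_j:=\phi_{W_j(R)},\qquad
\Psi:=\frac1{N(J+1)}\sum_{j=0}^J\frac{w_j}{D_j},\qquad
\tau:=\frac{J}{2(n+1)N}.
\end{equation}
Then $\Psi$ is a weight on $L+\tau K_X$. It is the normalized Fubini-Study weight of the system $\prod_jW_j(R)^{p/D_j}$, for any common multiple $p$ of the $D_j$. Locally $R$ is a holomorphic map $f$ to a Hermitian space $\C^r$, and by the Cauchy-Binet formula
\begin{equation}\label{eq:CB}
w_j=\log\Big|\bigwedge_{|\alpha|\le j}\frac{\partial^\alpha f}{\alpha!}\Big|^2 .
\end{equation}

\subsection{A Monge-Amp\`ere inequality for Wronskians}

\begin{thm}\label{thm:toda}
If $R$ generates $J$-jets at every point and $J\ge100$, then
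\[
\MA(\Psi)\ge\Big(\frac{\tau}{11}\Big)^n\exp\frac{\Psi-\phi_R/N}{\tau}.
\]
\end{thm}

\begin{proof}
Fix a point. Order the multi-indices by degree and then lexicographically. This order is compatible with addition. Let $\lambda_\alpha>0$ be the distance from $\partial^\alpha f$ to the span of the $\partial^\gamma f$ with $\gamma<\alpha$. Put $\mu_\alpha:=\lambda_\alpha^2/\alpha!$. Let $g_j$ and $u_j$ be the means of $\log\mu_\alpha$ over $|\alpha|=j$ and over $|\alpha|\le j$, respectively. Then $g_0=\phi_R$ and, by \eqref{eq:CB},
\begin{equation}\label{eq:uj}
D_ju_j=w_j+\sum_{|\alpha|\le j}\log\alpha!.
\end{equation}
In particular, $u_j$ and $g_j$ are unchanged by linear coordinate changes of determinant one.

\emph{Step 1.} Set $\xi_j:=g_{j+1}-g_j$. We claim that
\begin{equation}\label{eq:plucker}
\MA(u_j)^{1/n}\ge e^{\xi_j}\qquad(0\le j<J).
\end{equation}
Let $E_j$ be the holomorphic subbundle spanned by the $\partial^\alpha f$ with $|\alpha|\le j$. Differentiating the Gram determinant \eqref{eq:CB} gives $\partial_a\bar\partial_aw_j=\|\theta_a\|^2$. Here the norm is the Hilbert-Schmidt norm, and $\theta_a:E_j\to E_j^\perp$ sends $\partial^\alpha f$ to the projection of $\partial^{\alpha+1_a}f$.

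Let $e_\alpha$ be the orthogonal basis of $E_j$ given by the Gram-Schmidt process, with $|e_\alpha|=\lambda_\alpha$. If $|\alpha|=j$, then $\theta_ae_\alpha-\partial^{\alpha+1_a}f$ is a combination of the $\partial^\gamma f$ with $\gamma<\alpha+1_a$. Hence $|\theta_ae_\alpha|\ge\lambda_{\alpha+1_a}$ and
\[
\sum_a\partial_a\bar\partial_aw_j\ge\sum_{|\alpha|=j}\sum_a(\alpha_a+1)\frac{\mu_{\alpha+1_a}}{\mu_\alpha}.
\]
The coefficients $\alpha_a+1$ add up to $j+n$ for fixed $\alpha$, to $j+1$ for fixed $\alpha+1_a$, and to $nD_j$ in total. By the weighted arithmetic-geometric mean inequality the right hand side is at least $nD_je^{\xi_j}$. This holds after every linear coordinate change of determinant one. The infimum of the left hand side over these changes is $n\MA(w_j)^{1/n}$, which proves \eqref{eq:plucker}.

\emph{Step 2.} Let $U$ be the mean of $u_0,\dots,u_J$. We have
\[
u_j=g_0+\sum_{i<j}\Big(1-\frac{D_i}{D_j}\Big)\xi_i,
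\]
and the sum of the coefficients is the mean of $|\alpha|$, namely $nj/(n+1)$. Therefore $U=g_0+\sum_{i<J}b_i\xi_i$ with $0\le b_i\le1$ and
\[
B:=\sum_i b_i=\frac{nJ}{2(n+1)}=nN\tau .
\]
All the $u_j$ are psh. Minkowski's determinant inequality, \eqref{eq:plucker} and Jensen's inequality give
\[
\MA(U)^{1/n}\ge\frac1{J+1}\sum_{i<J}b_ie^{\xi_i}\ge\frac B{J+1}e^{(U-g_0)/B}.
\]
By \eqref{eq:uj}, $U-N\Psi$ is the mean of $\log\alpha!$ for a distribution in which each $\alpha_a$ has mean $N\tau$. Since $\log m!\ge m\log(m/e)$ and the latter function is convex, $U-N\Psi\ge B\log(N\tau/e)$. Thus
\[
\MA(\Psi)^{1/n}\ge\frac B{J+1}\,\frac\tau e\,\exp\frac{\Psi-\phi_R/N}{n\tau}.
\]
Finally, $B/(J+1)\ge J/(4J+4)\ge e/11$.
\end{proof}

\section{Convergence at the archimedean places}\label{sec:arch}

In this section and the next one $S$ has level $k$, and $R$ and $J$ are given by \eqref{eq:T}. We put
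\[
m:=q^3-qk_0,\qquad N:=kq^3,\qquad \eta:=k_0q^{-2},\qquad \phi_0:=\phi_{S_0}/k_0 .
\]
Then $R$ has level $N$, $\tau=1/(2(n+1)q)$, and
\begin{equation}\label{eq:R}
\phi_R/N=(1-\eta)\,\phi_S/k+\eta\,\phi_0 .
\end{equation}
If $k'$ is the level of $T_q(S)$, then $k_0$ divides $k'$ and
\begin{equation}\label{eq:next}
\phi_{T_q(S)}/k'=\Psi/(1+\beta\tau).
\end{equation}
Constants denoted by $C$ never depend on $q$, $k$ or $S$.

\subsection{Division}

We use the following theorem of Skoda \cite{Sk}. Let $G$ be a system of sections of $M$ without common zeros, let $E$ be a line bundle with a smooth psh weight $\phi_E$, and let $l\ge1$. Then every $\sigma\in H^0(X,K_X+E+(n+l+1)M)$ can be written as $\sum_{g\in G}g\,h_g$, with $h_g$ holomorphic and
\[
\sum_g\int|h_g|^2e^{-\phi_E-(n+l)\phi_G}d\lambda\le\Big(1+\frac nl\Big)\int|\sigma|^2e^{-\phi_E-(n+l+1)\phi_G}d\lambda .
\]
Fix a volume form $dV$ on $X$.

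\begin{lem}\label{lem:div}
Assume that $|\phi_S/k-\phi_0|\le A$ and $q\ge n+2$. Then every $\sigma\in H^0(X,NL)$ can be written as $\sum_{r\in R}c_rr$ with $c_r\in\C$ and
\[
\sum_r|c_r|^2\le e^{Cqk}\int_X|\sigma|^2e^{-\phi_R}dV,
\]
where $C$ depends on $A$.
\end{lem}

\begin{proof}
Take $G=S$ and $E=(qkk_0-(n+1)k-\beta)L$, with the corresponding non-negative multiple of $\phi_0$ as weight. Apply Skoda's theorem successively for $l=m,\dots,1$. Since $\phi_E+(n+1)\phi_S=(qkk_0-\beta)\phi_0+O(k)$, we get $\sigma=\sum_{s\in S^m}s\,h_s$ with $h_s$ of level $qkk_0$ and
\[
\sum_s\int|h_s|^2e^{-qk\phi_{S_0}}dV\le e^{Ck}\binom{m+n}n\int|\sigma|^2e^{-\phi_R}dV .
\]
Next take $G=S_0$ and $E=(k_0-\beta)L$, and divide each $h_s$ until the quotients have level $(n+2)k_0$. This costs a factor at most $C\binom{qk+n}{n}$. The quotients lie in a fixed finite dimensional space, which is spanned by $S_0^{n+2}$. The product of all the factors is at most $e^{Cqk}$.
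\end{proof}

\subsection{One step of the iteration}

\begin{prop}\label{prop:step}
Let $\mathcal H$ be a set of smooth weights $\phi$ on $L$ such that $\phi-\phi_0$ is bounded in $C^3$ and $i\partial\bar\partial\phi$ is bounded from below by a fixed K\"ahler form. The following holds for all large $q$. If $\phi\in\mathcal H$ and $|\phi_S/k-\phi|\le\delta\le1$, then
\[
\sup_X|\Psi-\phi-\tau\log\MA(\phi)-c|\le\delta+Cq^{-3/2},
\]
where the number $c$ only depends on $n$, $N$ and $J$.
\end{prop}

\begin{proof}
Fix $x\in X$. Choose coordinates centered at $x$ and a frame of $L$, on a ball of uniform radius, such that $|\phi-|z|^2|\le C|z|^3$. Both $\Psi$ and $\phi+\tau\log\MA(\phi)$ are weights on $L+\tau K_X$, so we may compare them in these trivializations. The second one then vanishes at $x$. Put
\[
B_\alpha:=\prod_a(eN/\alpha_a)^{\alpha_a},\quad\text{so that}\quad
\sup_{\C^n}|z^\alpha|^2e^{-N|z|^2}=1/B_\alpha .
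\]
It is enough to prove that, for $j\le J$,
\begin{equation}\label{eq:wj}
\Big|w_j(x)-\sum_{|\alpha|\le j}\log B_\alpha\Big|\le D_jN(\delta+Cq^{-3/2}).
\end{equation}
Note that $|\phi_R-N\phi|\le N(\delta+Cq^{-2})$, by \eqref{eq:R}.

\emph{The upper bound.} Apply Cauchy's inequality to $f$ on the polydisc with radii $(\alpha_a/N)^{1/2}$, which is contained in $\{|z|^2\le1/q\}$. It gives
\[
|\partial^\alpha f(x)/\alpha!|^2\le B_\alpha\,e^{N(\delta+Cq^{-3/2})}.
\]
The upper bound in \eqref{eq:wj} follows from \eqref{eq:CB} and Hadamard's inequality.

\emph{The lower bound.} Set $\rho:=4/q$ and
\[
u:=\frac\rho2\Big(\log\frac{|z|^2}\rho-\frac{|z|^2}\rho+1\Big)\quad\text{on }\{|z|^2\le\rho\},
\]
extended by zero. Then $u\le0$, $u$ is $C^1$ away from $x$, and $i\partial\bar\partial u\ge-\frac12i\partial\bar\partial|z|^2$. For large $q$ we therefore have $i\partial\bar\partial(\phi+u)\ge\frac13i\partial\bar\partial\phi$ on $X$.

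Let $\chi$ be a cut-off function which equals one on $\{|z|^2\le\rho\}$, is supported in $\{|z|^2\le2\rho\}$ and satisfies $|\bar\partial\chi|^2\le Cq$. For $|\alpha|\le J$, H\"ormander's estimate gives a section $v_\alpha$ with $\bar\partial v_\alpha=z^\alpha\bar\partial\chi$ and
\[
\int|v_\alpha|^2e^{-N(\phi+u)}dV\le\frac CN\int|\bar\partial\chi|^2|z^\alpha|^2e^{-N\phi}dV .
\]
Here we used that $u=0$ on the support of $\bar\partial\chi$. Near $x$ we have $Nu=2J\log|z|^2+O(1)$, and $2J\ge J+n$. Hence $v_\alpha$ vanishes to order greater than $J$ at $x$. The holomorphic section $\sigma_\alpha:=\chi z^\alpha-v_\alpha$ thus has $J$-jet $z^\alpha$ at $x$, and
\[
\int|\sigma_\alpha|^2e^{-N\phi}dV\le e^{CNq^{-3/2}}/B_\alpha .
\]
Since $qk=Nq^{-2}$, Lemma \ref{lem:div} gives linear forms $c^\alpha$ with $\sigma_\alpha=c^\alpha(f)$ and $|c^\alpha|^2\le e^{N(\delta+Cq^{-3/2})}/B_\alpha$. The Wronskian of $(\sigma_\alpha)_{|\alpha|\le j}$ equals one at $x$. It is also the pairing of $\bigwedge c^\alpha$ with the multivector in \eqref{eq:CB}. Hence $1\le e^{w_j(x)}\prod_\alpha|c^\alpha|^2$, which is the lower bound in \eqref{eq:wj}.
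\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Consider the normalized K\"ahler-Ricci flow
\[
\dot\omega_t=-\operatorname{Ric}\omega_t-\beta\omega_t,\qquad\omega_0=i\partial\bar\partial\phi_0 .
\]
It exists for all $t\ge0$ and converges exponentially fast in $C^\infty$ to a K\"ahler-Einstein metric. For $\beta\ge0$ this is due to Cao \cite{Ca}. For $\beta=-1$, when a K\"ahler-Einstein metric exists, it goes back to Perelman; see \cite{TZhu} and, for the statement in this form, \cite{CS}.

Write $\omega_t=i\partial\bar\partial\phi_t$ with $\int(\phi_t-\phi_0)dV=0$. The weights $\phi_t$ form a set $\mathcal H$ as in Proposition \ref{prop:step}, and they converge exponentially fast to a weight $\phi_{KE}$. Modulo constants, $\dot\phi_t=\log\MA(\phi_t)-\beta\phi_t$. The first two time derivatives of $\phi_t$ are bounded. So, modulo constants and uniformly in $t$,
\begin{equation}\label{eq:euler}
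\phi_{t+\tau}=\frac{\phi_t+\tau\log\MA(\phi_t)}{1+\beta\tau}+O(\tau^2).
\end{equation}

Let $\delta_i$ be the uniform distance, modulo constants, from the normalized weight of $T_q^i(S_0)$ to $\phi_{i\tau}$. Multiplying $S$ by a constant multiplies $T_q(S)$ by a constant. Hence Proposition \ref{prop:step}, \eqref{eq:next} and \eqref{eq:euler} give
\[
\delta_{i+1}\le(1-\tau)^{-1}(\delta_i+Cq^{-3/2})
\]
as long as $\delta_i\le1$. We have $\delta_0=0$, and $(1-\tau)^{-i}\le Cq^{1/4}$ for $i\le q\log q$. For large $q$ it follows by induction that
\[
\delta_i\le Cq^{-1/2}(1-\tau)^{-i}\le Cq^{-1/4}
\]
throughout this range. At the last step $i\tau\ge(\log q)/(2n+2)-1$, so $\phi_{i\tau}-\phi_{KE}$ is bounded by a constant times a negative power of $q$. \qed

\section{Convergence at the finite places}\label{sec:finite}

In this section $L=K_X$, $|\cdot|=|\cdot|_v$ and $\phi_S:=\log\max_{s\in S}|s|^2$. Inequalities between weights are understood at all $v$-adic points. Formulas \eqref{eq:Psi}, \eqref{eq:R} and \eqref{eq:next} keep their meaning. We assume that $k_0$ divides $k$.

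\subsection{Division}

Let $\cR$ be the integral closure of $\cO_F[S_0]$ in the section ring $F[S_0]$. It is finite over $\cO_F[S_0]$. A section of level $k$ lies in $\cR_v:=\cR\otimes\cO_v$ if and only if $|s|^2\le e^{k\phi_0}$.

Huneke's uniform Brian\c con-Skoda theorem \cite[Thm.~4.13]{Hu} applies to reduced rings of finite type over $\Z$. It provides an integer $c$ such that $\overline{I^{l+c}}\subset I^l$ for all $l$ and all ideals $I\subset\cR$, where the bar denotes integral closure. The same $c$ works for every $\cR_v$.

\begin{lem}\label{lem:divv}
Assume that $|\phi_S/k-\phi_0|\le A$ and $q\ge c$. Then every $\sigma\in H^0(X,NK_X)$ with $|\sigma|^2\le e^{\phi_R}$ can be written as $\sum_{r\in R}c_rr$ with $c_r\in F$ and $|c_r|^2\le e^{Ck}$. If $A=0$ and $\cR_v=\cO_v[S_0]$, one can take $C=0$.
\end{lem}

\begin{proof}
Choose $a=O(k)$ such that $\pi^aS\subset\cR_v$, and let $I$ be the ideal generated by $\pi^aS$. By assumption,
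\[
\log|\sigma|^2\le(m+c)\phi_S+(qk_0-c)k\phi_0+ckA .
\]
Integral dependence on a homogeneous ideal can be tested on discrete valuations centered at the homogeneous maximal ideal of $\cR_v$. Such a valuation defines a $v$-adic point together with a frame in which $\phi_0\le0$. Hence, for some $b=O(k)$,
\[
\pi^{a(m+c)+b}\sigma\in\overline{I^{m+c}}\subset I^m .
\]
This means that $\pi^{ac+b}\sigma=\sum_{s\in S^m}s\,h_s$ with $h_s\in\cR_v$ of level $qkk_0$. A fixed power of $\pi$ multiplies $\cR_v$ into $\cO_v[S_0]$, which gives the first claim. Under the additional assumptions all the powers of $\pi$ can be omitted.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Let $\kappa$ be the weight on $K_X$ defined by $\cK$. A pluricanonical form of level $k$ extends to $\cX$ if and only if $|s|^2\le e^{k\kappa}$. Thus $\phi_\cX\le\kappa\le\phi_0+C$.

\subsubsection*{The upper bound}

On a smooth scheme the operators $\partial^\alpha/\alpha!$ in \'etale coordinates preserve regular functions. The scheme $\cX$ is regular, and smooth over $\cO_v$ outside codimension two. Therefore Wronskians of forms which extend to $\cX$ extend to $\cX$.

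Let $\theta\ge0$ be such that $\pi^{\theta k}S$ extends, with $\theta k\in\Z$. By \eqref{eq:R} and \eqref{eq:next}, the corresponding number for $T_q(S)$ can be taken to be at most $(\theta+C\eta)/(1+\tau)$. After $i$ steps we get
\begin{equation}\label{eq:upper}
\phi_S/k\le\phi_\cX+C(1+\tau)^{-i}+C/q .
\end{equation}
The error tends to zero for $i=\lfloor q\log q\rfloor$.

\subsubsection*{Charts}

In the local description of $\cX$, replace $y_a$ by $1+y_a$ where necessary for $a>r$. This shows that the special fiber is covered by finitely many affine open sets on which $\cK$ is generated by a form
\[
\Omega_x=d\log x_1\wedge\dots\wedge d\log x_n,
\]
with $|\pi|\le|x_a|\le1$ at the points which reduce into the open set. For $d$ large, $dK_X$ is generated on the generic fiber of each open set by finitely many global sections $t$ such that all $tx_a$ are regular on $X$.

We obtain finitely many \emph{charts} $(t,x_1,\dots,x_n)$, say $\nu$ of them, such that every $v$-adic point is \emph{good} for at least one. By this we mean that, at the point, the $x_a$ are \'etale coordinates and
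\[
|\pi|\le|x_a|\le1,\qquad\log|t|^2\ge d\phi_0-C,\qquad\log|\Omega_x|^2=\kappa .
\]

Let $\Sigma=\{a\in\R_{\ge0}^n:\sum a_i\le1\}$, with barycenter $a^*$, and let $Q(a)=\frac\Lambda2|a-a^*|^2$. To a chart we attach the weight
\[
\rho:=\max\Big\{d\phi_0-\Lambda',\ \max_{a\in\Sigma}\big(\log|t\,x^a|^2-Q(a)\big)\Big\}
\]
on $dK_X$, where $|t\,x^a|$ stands for $|t|^{1-\sum a_i}\prod|tx_i|^{a_i}$. The difference $\rho-d\phi_0$ is bounded. We fix $\Lambda$ and then $\Lambda'$ so large that the following holds at every good point $y$. The second term gives the maximum, and it does so at
\[
a(y)=a^*+\Lambda^{-1}\big(\log|x_i(y)|^2\big)_i ,
\]
which lies in a fixed compact subset of the interior of $\Sigma$. Then, for $a\in\Sigma$,
\begin{equation}\label{eq:quad}
\log|t\,x^a|^2-Q(a)-\rho\ \
\begin{cases}\le0&\text{everywhere},\\ =-\frac\Lambda2|a-a(y)|^2&\text{at }y.\end{cases}
\end{equation}

\subsubsection*{The lower bound}

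Let $\psi_1$ be the normalized weight of a system of pluricanonical forms on $\cX$ without common zeros on $X$. Then $\psi_1\le\kappa$, and $\phi_\cX$ is the supremum of such weights. In the finitely generated case $\phi_\cX$ is itself such a weight. From now on constants may depend on $\psi_1$. Put $\varepsilon:=q^{-1/2}$ and
\[
\psi:=(1-\varepsilon)\psi_1+\frac\varepsilon{d\nu}\sum_{\rm charts}\rho .
\]
We claim that, if $|\phi_S/k-\phi_0|\le A$ and $\phi_S/k\ge\psi-\delta$ with $\delta\ge0$, then for large $q$
\begin{equation}\label{eq:claim}
\Psi\ge(1+\tau)\psi-\delta-Cq^{-3/2}.
\end{equation}

Fix a point $y$ and a chart for which it is good, with weight $\rho$. Let $P:=\lfloor\varepsilon N/(d\nu)\rfloor$. There is a section $\sigma'$ of level $N-dP$, non-zero at $y$, such that the function $\log|\sigma'|^2-(N\psi-P\rho)$ is within $C$ of its supremum at $y$. Indeed, each remaining summand of $\psi$ is a maximum, and we multiply suitable powers of the sections which realize these maxima at $y$. Real exponents are rounded within the smallest face of $\Sigma$ containing the maximizer, where the first variation vanishes, so the error is bounded. The level is corrected by a factor taken from one of finitely many fixed systems without common zeros.

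Let $\gamma\in\Z^n$ be a nearest lattice point to $Pa(y)$, and set
\[
\sigma_\alpha:=\sigma'\,t^P x^{\gamma+\alpha},\qquad|\alpha|\le J .
\]
Since $J/P\le Cq^{-1/2}$, we have $(\gamma+\alpha)/P\in\Sigma$. So the $\sigma_\alpha$ are regular sections of level $N$. By \eqref{eq:quad} the supremum of $\log|\sigma_\alpha|^2-N\psi$ exceeds its value at $y$ by at most $C+CJ^2/P\le CNq^{-3/2}$. Moreover, $\phi_R\ge N(\psi-\delta-C\eta)$. Applying Lemma \ref{lem:divv} to $\sigma_\alpha$ times a power of $\pi$, we can write $\sigma_\alpha=\sum_r c^\alpha_rr$ with
\[
\log|c^\alpha_r|^2\le\big(\log|\sigma_\alpha|^2-N\psi\big)(y)+N(\delta+Cq^{-3/2}).
\]

In the coordinates $x$ the Wronskian of the monomials $x^\alpha$, $|\alpha|\le j$, equals one. Multiplying all entries by a section multiplies the Wronskian by the $D_j$-th power of that section. Hence
\[
W_j\big((\sigma_\alpha)_{|\alpha|\le j}\big)=\Big(\prod_{|\alpha|\le j}\sigma_\alpha\Big)\,\Omega_x^{\,jD_j/(n+1)} .
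\]
Expanding the left hand side in Wronskians of $R$ and using the ultrametric inequality, we get at $y$
\[
\frac{w_j}{D_j}\ge N(\psi-\delta-Cq^{-3/2})+\frac j{n+1}\kappa .
\]
Averaging over $j$ and using $\kappa\ge\psi_1\ge\psi-Cq^{-1/2}$ proves \eqref{eq:claim}.

By \eqref{eq:next}, each step of the iteration thus replaces $\delta$ by $(\delta+Cq^{-3/2})/(1+\tau)$. For large $q$ this keeps $\delta$ below the maximum of one and its initial value. Together with \eqref{eq:upper}, this shows that $A$ can be chosen independently of $q$ and of the step. After $i$ steps
\[
\phi_S/k\ge\psi_1-C(1+\tau)^{-i}-Cq^{-1/2}.
\]
Combined with \eqref{eq:upper}, this proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor:tate}}

For all but finitely many $v$ we have $\cR_v=\cO_v[S_0]$, the closure $\cX$ of $X$ in the embedding $S_0$ is smooth over $\cO_v$, and $\cO(1)=k_0\cK$. Let $v$ be such a place, let $q\ge\max(c,k_0)$ and assume that $\phi_S/k=\phi_0$. By Lemma \ref{lem:divv}, $R$ spans $H^0(\cX,N\cK)$ over $\cO_v$. It therefore generates jets of order $N/k_0\ge J$ on $\cX$, and the normalized weight of $T_q(S)$ is again $\phi_0$.

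So $\phi_{S^{(q)}}/k(q)=\phi_\cX$ outside a finite set of places which is independent of $q$. At the remaining places the convergence is uniform, modulo constants at infinity, by Theorems \ref{thm:A} and \ref{thm:B}. \qed

\section{Arithmetic positivity, Calabi-Yau and Fano manifolds}\label{sec:arith}

\subsection{Integral weights}

Let $\cU$ be a smooth model of $X$, with no assumption on $K_X$. Let $\cL$ be a $\Q$-line bundle on $\cU$ whose restriction $L$ to $X$ is ample. A weight is now a collection $\phi=(\phi_\sigma)$ of weights on the manifolds $X_\sigma$. We call a weight $\chi$ \emph{integral} on $\cL$ if $\chi=\phi_S/k$ for a system $S$ in $H^0(\cU,k\cL)$ which defines a closed embedding of $X$. Such weights exist, by clearing denominators.

\begin{lem}\label{lem:arith}
Let $\chi$ be integral on $\cL$ and let $\tau$ be rational, with $0<\tau<\epsilon(L)/(2n+2)$. Then there is an integral weight $\Psi$ on $\cL+\tau\cK$ such that, for all $\sigma$,
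\[
\MA(\Psi_\sigma)\ge(\tau/11)^n\,e^{(\Psi_\sigma-\chi_\sigma)/\tau}.
\]
\end{lem}

\begin{proof}
Take $R=S^l$, $N=kl$ and $J=2(n+1)\tau N$, with $l$ large and divisible. Then $R$ spans $H^0(X,NL)$. If $A$ is ample and $\epsilon(A)>J+n$, then $K_X+A$ generates $J$-jets everywhere \cite[\S5.1]{La}. This applies to $A=NL-K_X$, since $J/N<\epsilon(L)$.

The system $\prod_jW_j(R)^{p/D_j}$ extends to $\cU$, because $\cU$ is smooth. It embeds $X$, because $W_0(R)=R$ does and the other factors have no common zeros. The inequality is Theorem \ref{thm:toda}.
\end{proof}

For a continuous weight $\phi$ on $L$ define
\[
\mu(\cL,\phi):=-\frac12\inf_{\chi\ \rm integral}\ \avg_\sigma\ \sup_{X_\sigma}(\chi_\sigma-\phi_\sigma).
\]
If $P$ is a point of $\cU$ over the integers of a finite extension of $F$, then $h_\chi(P)\ge0$ by the product formula. Hence $\mu(\cL,\phi)\le h_\phi(P)$. By Rumely's theorem \cite{MB}, such a point exists on every irreducible, separated, surjective $\cO_F$-scheme of finite type with geometrically irreducible generic fiber. Therefore
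\begin{equation}\label{eq:finite}
\mu(\cL,\phi)<\infty .
\end{equation}

\subsection{The K\"ahler-Ricci flow}

Let $\phi_0$ be any smooth strictly psh weight on $L$. The flow $\dot\phi_t=\log\MA(\phi_t)$ defines weights on $L+tK_X$, and it exists as long as this class is ample \cite{TZ}.

\begin{thm}\label{thm:flow}
Let $t>0$ be rational with $L+tK_X$ ample, and put $\epsilon:=\min\{\epsilon(L),\epsilon(L+tK_X)\}$. Then
\[
\mu(\cL+t\cK,\phi_t)\ge\mu(\cL,\phi_0)-\frac{nt}2\log\frac{30}{\min\{t,\ \epsilon/(4n+4)\}} .
\]
\end{thm}

\begin{proof}
Let $l$ be the least positive integer such that $\tau:=t/l<\epsilon/(2n+2)$. Then $\tau\ge\min\{t,\epsilon/(4n+4)\}$. By concavity, $\epsilon(L+sK_X)\ge\epsilon$ for $0\le s\le t$.

As in \cite{TZ}, consider the global function $H:=s\dot\phi_s-(\phi_s-\phi_0)-ns$. It vanishes at $s=0$ and satisfies $(\partial_s-\Delta_{\omega_s})H=-\operatorname{tr}_{\omega_s}\omega_0\le0$. Thus $H\le0$, that is,
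\[
\MA(\phi_\tau)\le e^n\,e^{(\phi_\tau-\phi_0)/\tau}.
\]
Let $\chi$ and $\Psi$ be as in Lemma \ref{lem:arith}. On each $X_\sigma$ we have $\MA(\Psi)\le\MA(\phi_\tau)$ at a maximum point of $\Psi-\phi_\tau$. Comparing the two inequalities at that point gives
\[
\sup(\Psi-\phi_\tau)\le\sup(\chi-\phi_0)+n\tau\log(11e/\tau).
\]
Repeat this $l$ times and note that $11e<30$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

Put $\psi:=\frac1k\log\sum|s_i|^2$ and $V_\sigma:=\int_{X_\sigma}e^{-\psi}d\lambda$. Since $\cU$ is regular, $L$ extends to a line bundle $\cL$ on $\cU$. By Yau's theorem \cite{Ya} and \eqref{eq:vol}, there is a smooth strictly psh weight $\phi$ on $L$ with
\[
\MA(\phi_\sigma)=c_\sigma e^{-\psi_\sigma},\qquad c_\sigma=\frac{\pi^nL^n}{n!\,V_\sigma}.
\]

Let $\chi$, $\tau$ and $\Psi$ be as in Lemma \ref{lem:arith}. The weight $\chi':=\Psi+\tau\psi$ comes from a product of systems, so it is integral on $\cL$. On $X_\sigma$ set $a:=\sup(\chi-\phi)$ and $a':=\sup(\chi'-\phi)$. Since $\psi$ is psh, we have $i\partial\bar\partial\Psi\le i\partial\bar\partial\phi$ at a maximum point of $\chi'-\phi$. At that point also $\Psi-\chi\ge a'-a-\tau\psi$. Therefore
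\[
c_\sigma e^{-\psi}\ge\MA(\Psi)\ge(\tau/11)^n\,e^{(a'-a)/\tau}\,e^{-\psi}.
\]
Averaging over $\sigma$ and optimizing over $\chi$ gives
\[
\mu(\cL,\phi)\ge\mu(\cL,\phi)-\frac\tau2\avg_\sigma\log\big(c_\sigma(11/\tau)^n\big).
\]
By \eqref{eq:finite} the last average is non-negative. Letting $\tau\to\epsilon(L)/(2n+2)$, we obtain
\[
\avg_\sigma\log V_\sigma\le\log\Big(\frac{(22\pi)^n(n+1)^n}{n!}\,\frac{L^n}{\epsilon(L)^n}\Big).
\]
Finally, $(n+1)^n\le e^nn!$ and $22\pi e<188$. \qed

\subsection{Proof of Corollary \ref{cor:CY}}

Let $\cU$ be a smooth model over a finite extension, which we again call $F$. After a base change we may assume that $L$ is defined over $F$. In each fiber, remove the components on which a local generator of the fractional ideal $H^0(\cU,\cK)$ vanishes. This leaves a smooth model with the same $H^0(\cU,\cK)$, on which $\cK$ is the pull-back of that ideal. For $k$ the class number, $-k\cK$ then has a nowhere vanishing section. For this section
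\[
\widehat{\deg}\,H^0(\cU,\cK)/[F:\Q]=-\tfrac12\avg_\sigma\log V_\sigma ,
\]
so the first inequality follows from Theorem \ref{thm:C}. The line bundle $\frac12(n^2+n+2)L$ is globally generated \cite{AS}. Hence its Seshadri constant is at least one, which gives the second inequality.

Let now $X$ be a K3 surface over $\bar\Q$. By continuity it is enough to find an ample real class $L'$ with $L'^2/\epsilon(L')^2$ bounded by an absolute constant. The N\'eron-Severi lattice is even and hyperbolic, of rank at most $20$.

First, there is a real class $L$ with $L^2=1$ such that $|L\cdot f|\ge1/\sqrt2$ for all non-zero isotropic lattice vectors $f$. Indeed, if such vectors exist, choose a primitive one $f$ and take $L$ with $L\cdot f=1/\sqrt2$. Any isotropic lattice vector $f'$ which is not a multiple of $f$ satisfies $1\le|f\cdot f'|\le2|L\cdot f|\,|L\cdot f'|$.

The Euclidean norm $\|D\|^2:=2(L\cdot D)^2-D^2$ is then at least one on non-zero lattice vectors. By packing, at most $7^{20}$ of them have $\|D\|\le3$. For each of these, the slab $\{L':|L'\cdot D|<c\}$ has width at most $2c$. So for some absolute constant $c\in(0,1)$ there is a class $L'$ outside all the slabs with $\|L'-L\|\le1/10$. In particular, $1/2\le L'^2\le2$. If $D^2\in\{0,-2\}$ and $\|D\|>3$, then $|L\cdot D|\ge\|D\|/2$, and hence $|L'\cdot D|>1$. Thus $|L'\cdot D|\ge c$ for all $D\neq0$ with $D^2\in\{0,-2\}$. After applying a sign change and an element of the Weyl group, we may assume that $L'$ is ample.

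Let $\Gamma$ be an irreducible curve with a point of multiplicity $m$. By adjunction, $m(m-1)\le\Gamma^2+2$. If $\Gamma^2\le0$, then $m\le2$ and $L'\cdot\Gamma\ge c$. If $\Gamma^2>0$, then $m\le2\sqrt{\Gamma^2}$, while $L'\cdot\Gamma\ge\sqrt{\Gamma^2/2}$ by the Hodge index theorem. In both cases $L'\cdot\Gamma/m\ge c/3$. \qed

\subsection{Proof of Corollary \ref{cor:Fano}}

Apply the reduced fiber theorem \cite{BLR} at the finitely many bad primes. It gives a finite extension $F'$ such that the normalization of $\cX_{\cO_{F'}}$ has reduced fibers. The smooth locus $\cU$ of this normalization is a smooth model.

At the generic points of its fibers $\cX$ is regular, hence a local complete intersection over $\cO_F$. At the points of $\cU$ above them, $\cK_\cU$ is therefore the pull-back of $\cK_\cX$ multiplied by the conductor ideal. It follows that sections of $-k\cK_\cX$ pull back to sections of $-k\cK_\cU$.

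Let $c<\inf h_\phi$. By Zhang's arithmetic Nakai-Moishezon criterion \cite[Thm.~4.2 and Cor.~5.7]{Zh}, for $k$ large and divisible $H^0(X,-kK_X)$ has a basis $S$ of sections which extend to $\cX$ and satisfy $|s|^2\le e^{k(\phi-2c)}$ on every $X_\sigma$. The number of members of $S$ grows polynomially in $k$, so
\[
\int_{X_\sigma}e^{-\phi_S/k}d\lambda\ge e^{2c-o(1)} .
\]
Theorem \ref{thm:C} with $L=-K_X$ now gives the first inequality. The second one follows from the boundedness of Fano manifolds of dimension $n$ \cite{KMM}. \qed

\end{document}
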